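# Quantum cohomology of conical Mori contractions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Mori's theory attaches rational curves to the $K$-negative extremal rays of a complex projective manifold. Gromov–Witten theory counts rational curves in a way that depends only on the deformation class of the symplectic form. Ruan [13] began the comparison of the two theories, for surfaces and threefolds. In higher dimensions, Z. Tian [18] stated the expectation that every extremal ray remains effective under symplectic deformation. He observed that this would follow if each ray carried a nonzero Gromov–Witten invariant, and he treated several types of rays on fourfolds. For rays of fiber type the nonvanishing goes back to Kollár [7] and Ruan [14]. Wiśniewski [19] showed that the rays not detected by the hard Lefschetz theorem contain rational curves moving in the expected dimension.

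The difficulty lies with the remaining birational contractions, and especially with the small ones. Their curves miss the general point, the moduli spaces usually have excess dimension, and the virtual classes have no evident sign. When the obstruction bundle can be written down, one can integrate its Euler class, as Qin and Ruan [12] do for extremal curves in projective bundles. In general no such description exists. In this paper we prove the nonvanishing in every dimension for contractions which are locally quasi-homogeneous. The fibers may be singular, and no assumption is made on the moduli spaces.

Our argument has two ingredients. The first is the shift operator of equivariant quantum cohomology [2, 4], which refines Seidel's representation [15]. (McDuff [9] used that representation to produce rational curves on closed manifolds with circle actions.) We show that if quantum multiplication by $c_1$ is nilpotent, then the shift operator forces the *equivariant* eigenvalues to equal their classical values. The equivariant descendant invariants must then decay very rapidly. The second ingredient is a pair of lower bounds which rule out this decay. Such a comparison of growth rates was used for Fano manifolds in the proof of the generalized Mukai conjecture [11]. One of our two bounds adapts the estimates of [11] and of Wu [20].

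A *conical contraction* is a projective morphism $\varphi:W\to Y=\operatorname{Spec}H^0(W,\mathcal O_W)$ of complex varieties, together with an action of $T=\mathbb C^*$ on $W$, such that:

* $W$ is smooth and connected, $-K_W$ is $\varphi$-ample, and $\varphi$ is not an isomorphism;
* there is a point $o\in Y$ with $\lim_{t\to0}t\cdot y=o$ for all $y\in Y$.

We call $\varphi^{-1}(o)$ the central fiber.

Now let $X$ be a projective manifold, $R$ a $K_X$-negative extremal ray, and $\varphi:X\to Y$ its contraction. Let $\Sigma\subset Y$ be the locus of positive-dimensional fibers, and let $Z$ be an irreducible component of $\Sigma$. Intersect $\dim Z$ general very ample divisors to obtain $Y'\subset Y$, and choose $y\in Y'\cap Z$. Then $X'=\varphi^{-1}(Y')$ is smooth and $y$ is isolated in $\Sigma\cap Y'$. Let $F$ be the reduced fiber over $y$. We call the analytic germ $(X',F)$ a *transversal germ* of $R$.

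**Conjecture** (cf. [13, 18]). *There are a nonzero class $\beta\in R$ and classes $\alpha,\gamma\in H^*(X)$ with $\langle\alpha,\gamma\rangle^X_{0,2,\beta}\ne0$.*

Our first result verifies the conjecture in the following cases.

**Theorem A.** *The conjecture holds for $R$ if some transversal germ satisfies one of these conditions:*

(i) *$(X',F)$ is isomorphic to the germ of a conical contraction along its central fiber;*

(ii) *$\varphi$ is small and the singularity $(Y',y)$ is quasi-homogeneous;*

(iii) *$F$ is smooth and its conormal bundle in $X'$ is ample.*

No group action on $X$ itself is required. We do not prove the conjecture for arbitrary rays: our method needs a smooth local model with a $\mathbb C^*$-action.

Theorem A is deduced from a local statement, which holds for all conical contractions. In it, a curve class $\beta$ is weighted by $q^{-K_W\cdot\beta}$.

**Theorem B.** *For every conical contraction $W\to Y$, the class $c_1(W)$ is not nilpotent in the non-equivariant small quantum cohomology of $W$.*

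When $Y$ is a point, this is close to the results of [11], and we claim nothing new. Our concern is the noncompact case. Theorem A gives Tian's expectation for the same rays.

**Corollary C.** *Let $R$ be as in Theorem A. Every symplectic form deformation equivalent to a Kähler form on $X$ is positive on $R$. On every compact Kähler manifold symplectically deformation equivalent to $X$, some nonzero class in $R$ is represented by a connected union of rational curves.*

The paper is arranged as follows. In section 2 we recall the shift operator. In section 3 we prove the two lower bounds. Section 4 contains the proof of Theorem B, and section 5 those of Theorem A and Corollary C. Some examples are given in section 6.

## 2. The shift operator of a conical contraction

In sections 2–4, $\varphi:W\to Y$ is a conical contraction. Cohomology has complex coefficients, and we use only its even part, graded by half the real degree.

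The components $F_0,\dots,F_s$ of $W^T$ are smooth and projective. Every point of $W$ has a limit as $t\to0$. The attracting set of $F_i$ is open precisely when the normal bundle of $F_i$ has no negative weight. Since $W$ is irreducible, this happens for exactly one component, which we call $F_0$. Write $H_T^*(\mathrm{pt})=\mathbb C[\lambda]$, and let $m_i$ be the sum of the normal weights along $F_i$. Then
$$c_1^T(W)|_{F_i}=m_i\lambda+\delta_i,\qquad \delta_i=c_1(W)|_{F_i}.$$

We refer to [4, §2] for the following facts. The module $H_T^*(W)$ is free over $\mathbb C[\lambda]$, and its reduction modulo $\lambda$ is $H^*(W)$. Fix a homogeneous basis $e_1=1,e_2,\dots,e_r$, of degrees $g_1,\dots,g_r$. The evaluation maps on spaces of stable maps to $W$ are proper, so the quantum product is defined without inverting $\lambda$. Let
$$A(q,\lambda)=\sum_{d\ge0}q^dA_d(\lambda)$$
be the matrix of small quantum multiplication by $c_1^T(W)$. Give $q$, $\lambda$ and a further variable $z$ degree one. The $(a,b)$ entry of $A$ is homogeneous of degree $1+g_b-g_a$, and hence is a polynomial. The matrix $A(q,0)$ is non-equivariant quantum multiplication by $c_1(W)$.

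Put $V=\bigoplus_iH^*(F_i)$, and fix a basis of $V$ made of homogeneous classes on the components. Let $B(\lambda)$ be the operator $\bigoplus_i(m_i\lambda+\delta_i)$ on $V$. The fundamental solution $M$ is defined, using the localized pairing, by
$$(M\alpha,\gamma)=(\alpha,\gamma)+\sum_{\beta\neq0}q^{-K_W\cdot\beta}\Big\langle\alpha,\frac{\gamma}{z-\psi}\Big\rangle^{W,T}_{0,2,\beta}.$$
Let $L=\sum_{d\geq 0}q^dL_d(\lambda,z)$ be the matrix of $M$ followed by restriction to $W^T$. Each $L_d$ is rational in $\lambda$ and $z$. The matrix $L_0$ is polynomial in $\lambda$, and it is invertible over $\mathbb C(\lambda)$ by localization. With $\theta=q\,\partial/\partial q$, the quantum differential equation and the divisor equation give
$$z\,\theta L=LA-BL. \tag{2.1}$$

Let $x_\alpha$ be the Chern roots of the normal bundle of $F_i$, and $w_\alpha$ the corresponding weights. Put
$$\Delta_i=q^{m_0-m_i}\,
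\frac{\prod_{w_\alpha>0}\prod_{c=0}^{w_\alpha-1}(x_\alpha+w_\alpha\lambda-cz)}
{\prod_{w_\alpha<0}\prod_{c=1}^{-w_\alpha}(x_\alpha+w_\alpha\lambda+cz)},
\qquad \Delta=\bigoplus_i\Delta_i. \tag{2.2}$$

**Theorem 2.3** (Iritani [4, Theorem 3.14 and Remark 3.10]). *There is a matrix $S$ with entries in $\mathbb C[\lambda,z][[q]]$ such that*
$$L(\lambda)\,S(\lambda)=\Delta(\lambda)\,L(\lambda-z). \tag{2.4}$$

Here $S$ is the matrix of the shift operator at $\tau=0$. It has no denominators because our cocharacter is semi-negative in the sense of [4]. The difference of section classes $\sigma_i-\sigma_{\min}$ occurring there has anticanonical degree $m_0-m_i$.

The operator $L$ preserves degrees and $\Delta$ has degree $m_0$. Hence the $(a,b)$ entry of $S$ is a homogeneous polynomial in $q,\lambda,z$ of degree $m_0+g_b-g_a$.

**Lemma 2.5.** (i) $A(\lambda)S+z\,\theta S=S\,A(\lambda-z)+m_0zS$.

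(ii) *The determinant of $S|_{z=0}$ is not identically zero.*

*Proof.* (i) Let $\mathbf m=\bigoplus_i m_i$. Then $\theta\Delta=(m_0-\mathbf m)\Delta$ and $B(\lambda-z)=B(\lambda)-z\mathbf m$, and $B$ commutes with $\Delta$. Apply $z\theta$ to (2.4) and use (2.1). The left side becomes $L(AS+z\theta S)-BLS$. The right side becomes
$$\Delta L(\lambda-z)A(\lambda-z)+(m_0z-B)\Delta L(\lambda-z)=L\big(SA(\lambda-z)+m_0zS\big)-BLS.$$
Since $L$ is invertible, (i) follows.

(ii) By (2.1), $\det L=\det L_0\cdot\exp\big(\sum_{d\ge1}q^d\operatorname{tr}A_d/(dz)\big)$. Therefore
$$\det S=\det\Delta\cdot\frac{\det L_0(\lambda-z)}{\det L_0(\lambda)}\cdot
\exp\Big(\sum_{d\ge1}q^d\,\frac{\operatorname{tr}A_d(\lambda-z)-\operatorname{tr}A_d(\lambda)}{dz}\Big).$$
As a series in $q$, each factor is regular and nonzero at $z=0$. ∎

## 3. Lower bounds for Gromov–Witten invariants

In this section we set $z=1$ and regard $\lambda$ as a complex variable. The norm of a matrix is the largest absolute value of its entries. Equation (2.1) reads
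$$dL_d+BL_d-L_dA_0=\sum_{j\ge1}L_{d-j}A_j.$$
The operator on the left has eigenvalues $d+(m_i-m_{i'})\lambda$. Hence $L_d(\lambda)$ can have a pole only where
$$j+(m_i-m_{i'})\lambda=0\quad\text{for some } i,i' \text{ and } 1\le j\le d. \tag{3.1}$$
In particular, all its poles satisfy $|\lambda|\le d$.

For $0<\eta\le1$, call $\lambda$ *$\eta$-regular* if $|j+(m_i-m_{i'})\lambda|\ge\eta$ for all $i,i'$ and all integers $j\ge1$. We say that $L$ *decays rapidly* if, for every such $\eta$ and every $\Theta\ge1$, there is a $\lambda_0$ such that
$$\|L_d(\lambda)\|\le e^{|\lambda|}\,(\Theta|\lambda|)^{-d} \tag{3.2}$$
for all $d\ge0$ and all $\eta$-regular $\lambda$ with $|\lambda|\ge\lambda_0$.

We shall show that this never happens. The positive constants $C_1,C_2,\dots$ below do not depend on $\Theta$, $k$ or $d$.

**Lemma 3.3.** *If $W^T$ is disconnected, then $L$ does not decay rapidly.*

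*Proof.* Choose $i\ne0$ and a point $x\in F_i$. Let $\nu\ge1$ be the number of negative weights at $x$. For $k\geq1$, put
$$S^{(k)}(\lambda)=S(\lambda)S(\lambda-1)\cdots S(\lambda-k+1)=\sum_jq^jS^{(k)}_j(\lambda).$$
Iterating (2.4) gives
$$L(\lambda)S^{(k)}(\lambda)=\Delta(\lambda)\cdots\Delta(\lambda-k+1)L(\lambda-k).$$
Apply this to $e_1=1$, restrict to $x$, and take the coefficient of $q^{\ell}$, where $\ell=k(m_0-m_i)$. On the right only $L_0$ contributes, and we obtain
$$\sum_{d=0}^{\ell}\big(L_d(\lambda)S^{(k)}_{\ell-d}(\lambda)\,e_1\big)\big|_x
=\frac{\prod_{w_\alpha>0}\prod_{c=0}^{kw_\alpha-1}(w_\alpha\lambda-c)}
{\prod_{w_\alpha<0}\prod_{c=1}^{k|w_\alpha|}(w_\alpha\lambda+c)}. \tag{3.4}$$

Fix $0<\eta\le1/2$ with $\eta\,|m_j-m_{j'}|\le1/2$ for all $j,j'$. Every point of the circle $|\lambda-k|=\eta$ is $\eta$-regular. By (3.1), the only possible pole of (3.4) inside this circle is $\lambda=k$. Multiply (3.4) by $(\lambda-k)^{\nu-1}$ and take the residue at $k$.

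The right side of (3.4) has a pole of order exactly $\nu$ at $k$. So the residue has absolute value
$$\frac{\prod_{w_\alpha>0}(kw_\alpha)!}{\prod_{w_\alpha<0}|w_\alpha|\,(k|w_\alpha|-1)!}\ \ge\ C_1^{-k}\,k^{km_i}, \tag{3.5}$$
where we used $(j/e)^j\le j!\le j^j$.

On the left side, the terms with $d<k$ are holomorphic at $k$ and contribute nothing. To estimate the others, let $G=\operatorname{diag}(g_a)$. By homogeneity, $\|k^GS\,k^{-G}\|\le C_2k^{m_0}$ whenever $|q|=k$ and $|\lambda|\le2k$. Multiplying $k$ such matrices and applying Cauchy's inequality in $q$ gives
$$\|S^{(k)}_j(\lambda)\|\le C_3^k\,k^{km_0-j}\qquad(|\lambda-k|=\eta).$$

Suppose that $L$ decays rapidly, and take $\Theta\ge4$. On the circle, $k/2\le|\lambda|\le2k$. For large $k$, the absolute value of the residue is therefore at most
$$r\sum_{d\ge k}e^{2k}\Big(\frac{2}{\Theta k}\Big)^dC_3^k\,k^{km_i+d}\ \le\ (C_4/\Theta)^k\,k^{km_i}.$$
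This contradicts (3.5) once $\Theta>C_1C_4$. ∎

When the fixed locus is connected, we use the rational curves inside it.

**Lemma 3.6.** *If $W^T=F$ is connected, then $F$ is the reduced central fiber. It has positive dimension and is uniruled.*

*Proof.* The central fiber is projective. A non-fixed point of it would have a limit as $t\to\infty$, and there would be a negative weight at that limit. Since $F=F_0$, there is no such point.

If $F$ were a point, $\varphi$ would be finite near $o$, and hence finite everywhere by the action. It would then be an isomorphism, which is excluded.

Finally, extend $\varphi$ to a morphism $\overline W\to\overline Y$ of projective varieties with $\overline W$ smooth. Let $H$ be the pullback of an ample divisor on $\overline Y$. Each point of $F$ lies on a curve $C\subset F$, and $K_{\overline W}\cdot C<0$ while $H\cdot C=0$. By the theorem of Miyaoka and Mori [6, II.5.8], the point lies on a rational curve of $H$-degree zero. That curve is contained in $F$. ∎

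We need a construction for stable maps to projective space, taken from [10] and [11, §§3.2, 3.3, 3.5]. The *root* of a one-pointed genus zero stable map is the component carrying the marking. The *branches* are the trees attached to the root.

Fix $x\in\mathbb P^N$. On the fiber $\mathrm{ev}^{-1}(x)\subset\overline M_{0,1}(\mathbb P^N,b)$ there is a morphism $\Phi$ to a weighted projective stack with weights at most $b$. It has the following properties:

* (a) $\Phi^*c_1(\mathcal O(1))=\psi$.
* (b) The value of $\Phi$ depends only on the map on the marked root, the attaching points, and the degrees of the branches.
* (c) $\Phi$ embeds the open substack of maps with irreducible domain.
* (d) Every integral closed substack of dimension $h$ of the target has degree at least $b^{-(h+1)}$.

To construct $\Phi$, one replaces each branch by a base point and puts the marking at infinity. This gives a tuple of polynomials, whose normalized coefficients are the weighted coordinates. Property (d) follows by degenerating to a monomial ideal.

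The boundary estimate below follows [11, §3.4] and [20, Lemma 2.4]. Those estimates assume positivity of the anticanonical degrees of the branches, which we do not know on $F$. We avoid this assumption by working only in selected degrees.

**Lemma 3.7.** *If $W^T=F$ is connected, then $L$ does not decay rapidly.*

*Proof.* Write $N_{F/W}=\bigoplus_{w>0}N_w$. For $\beta\in H_2(F;\mathbb Z)$, put
$$d_\beta=-K_W\cdot\beta,\qquad c_\beta=-K_F\cdot\beta.$$
Call $\beta$ *free* if it is the class of a nonconstant free map $\mathbb P^1\to F$. Free classes exist by Lemma 3.6. They satisfy $c_\beta\ge2$, and they are closed under addition [6, II.3 and II.7].

Choose a very general point $x\in F$ with two properties. Every nonconstant map $\mathbb P^1\to F$ through $x$ is free. Moreover, if $x$ lies in the image of $\mathrm{ev}:\overline M_{0,1}(F,\gamma)\to F$ for some $\gamma$, then this evaluation map is surjective. Let $\mathfrak M_\beta\subset\overline M_{0,1}(F,\beta)$ be the fiber over $x$. Its virtual dimension is $c_\beta-2$.

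*Localization.* Put $a_d(\lambda)=(L_d(\lambda)e_1)|_x$. Let $\pi$, $f$ and $\sigma$ be the universal curve, map and section. The string equation and virtual localization [3] give
$$a_d(\lambda)=\sum_{d_\beta=d}\int_{[\mathfrak M_\beta]^{\mathrm{vir}}}\frac{1}{(1-\psi)\;e_T\big(R\pi_*(f^*N_{F/W}(-\sigma))\big)}.$$
The complex $R\pi_*(f^*N_w(-\sigma))$ has rank $c_1(N_w)\cdot\beta$, and these ranks add up to $d-c_\beta$. So the inverse Euler class equals
$$\kappa_\beta\,\lambda^{c_\beta-d}\sum_{j\ge0}\gamma_j\lambda^{-j},\qquad \kappa_\beta=\prod_ww^{-c_1(N_w)\cdot\beta}>0,$$
where $\gamma_j$ is a characteristic class of degree $j$ and $\gamma_0=1$. Thus $a_d$ is the Laurent polynomial
$$a_d(\lambda)=\sum_{h\ge0}a_{d,h}\,\lambda^{h+2-d},\qquad
a_{d,h}=\sum_{d_\beta=d}\kappa_\beta\int_{[\mathfrak M_\beta]^{\mathrm{vir}}}\psi^h\,\gamma_{c_\beta-2-h}. \tag{3.8}$$

*The choice of degree.* Let $c(d)$ be the largest value of $c_\beta$ among free classes with $d_\beta\le d$, and let it be zero if there are none. Then $c(d)\to\infty$. Since $-K_W|_F$ is ample, we have $c(d)\le C_5d$, and $\kappa_\beta\ge C_6^{-d_\beta}$ for effective $\beta$. There are infinitely many $d$ with
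$$c(d)>c(d-1).$$
Fix such a $d$, and put $h=c(d)-2$. Embed $F$ by a fixed very ample multiple $-aK_W|_F$, so that $\Phi$ is defined on $\mathfrak M_\beta$ with $b=ad$.

*The boundary.* We claim that for $d_\beta=d$, the image under $\Phi$ of the maps with reducible domain has dimension less than $h$. There are finitely many choices for the classes of the root and branches, so we fix one.

Call a branch *movable* if the evaluation map for its class is surjective. Let $u$ be the number of movable branches. The class of a movable branch is represented by a stable map through $x$, which has a free component. Hence there is a free class whose $-K_W$-degree is at most that of the branch.

Suppose the root is nonconstant, of class $\beta_0$. It is free, so it moves in dimension $c_{\beta_0}-2$. A branch which is not movable is attached over a fixed closed subset of $F$ missing $x$. It therefore has finitely many possible positions on a given root. By (b), the image has dimension at most $c_{\beta_0}-2+u$. There are two cases.

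* If $u=0$, this is less than $h$, because $d_{\beta_0}<d$ gives $c_{\beta_0}\le c(d-1)<c(d)$.
* If $u\ge1$, add to $\beta_0$ the free classes found above. This gives $c_{\beta_0}+2u\le c(d)$, so the dimension is at most $h-u$.

Suppose the root is constant. Then all branches are movable, $u\ge2$, and $2u\le c(d)$. The dimension is at most $u-2\le h-u$. This proves the claim.

*The lower bound.* By (a), we can compute $a_{d,h}$ by pushing forward the $h$-cycles $\gamma_{c_\beta-2-h}\cap[\mathfrak M_\beta]^{\mathrm{vir}}$ under $\Phi$.

If $c_\beta<c(d)$, there is no term. If $c_\beta>c(d)$, then $\beta$ is not free, every map in $\mathfrak M_\beta$ is reducible, and the push-forward vanishes by the claim.

If $c_\beta=c(d)$, the maps with irreducible domain form an unobstructed open substack of dimension $h$. The virtual class differs from its closure by a cycle supported on the boundary. By the claim and (c), the push-forward is an effective sum of integral substacks.

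Since $c(d)>c(d-1)$, some free class has $d_\beta=d$ and $c_\beta=c(d)$. Free maps of this class pass through the very general point $x$, so its push-forward is nonzero. Property (d) now gives
$$a_{d,h}\ \ge\ C_6^{-d}(ad)^{-(h+1)}\ \ge\ C_7^{-d}\,d^{-c(d)}. \tag{3.9}$$

On the other hand, there is only one $m_i$, so every $\lambda$ is $1$-regular. If $L$ decays rapidly, apply Cauchy's inequality to (3.8) on the circle $|\lambda|=d$. For large $d$ it gives
$$a_{d,h}\le e^d(\Theta d)^{-d}\,d^{\,d-c(d)}=(e/\Theta)^d\,d^{-c(d)}.$$
This contradicts (3.9) once $\Theta>eC_7$. ∎

## 4. Proof of Theorem B

We restate Theorem B in the notation of section 2.

**Theorem 4.1.** *The matrix $A(q,0)$ is not nilpotent.*

In view of Lemmas 3.3 and 3.7, it suffices to prove the next two lemmas. Equation (4.4) in the first proof is a form of the Lagrangian property of equivariant quantum cohomology (cf. [17]).

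**Lemma 4.2.** *If $A(q,0)$ is nilpotent, then the characteristic polynomial of $A(q,\lambda)$ does not depend on $q$.*

*Proof.* Write $S=S^0+zS^1+\cdots$. By Lemma 2.5, $S^0$ is invertible over $\mathbb C(q,\lambda)$ and commutes with $A$. The coefficient of $z$ in Lemma 2.5 (i) is
$$AS^1-S^1A+\theta S^0=-S^0\,\partial_\lambda A+m_0S^0. \tag{4.3}$$

Let $\mathbb K$ be the field of Puiseux series in $\lambda$ over an algebraic closure of $\mathbb C(q)$. It is algebraically closed and carries the derivations $\theta$ and $\partial_\lambda$. Write $\operatorname{ord}$ for the order in $\lambda$.

Let $p\in\mathbb K$ be an eigenvalue of $A$, of multiplicity $u$. Let $P$ be the projector onto its generalized eigenspace. It commutes with $A$ and $S^0$. Put $\sigma=\det(PS^0+1-P)\in\mathbb K^*$.

For any derivation $\partial$, the identity $P^2=P$ shows that $\partial P$ is off-diagonal with respect to $\operatorname{im}P\oplus\ker P$. Thus $\operatorname{tr}(Q\,\partial P)=0$ for every $Q$ commuting with $P$. It follows that
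$$\operatorname{tr}(P\,\partial_\lambda A)=\partial_\lambda\operatorname{tr}(PA)=u\,\partial_\lambda p,\qquad
\operatorname{tr}\big(P(S^0)^{-1}\theta S^0\big)=\theta\sigma/\sigma.$$
Multiply (4.3) on the left by $P(S^0)^{-1}$ and take traces. This matrix commutes with $A$, so the commutator drops out. We obtain
$$u\,(m_0-\partial_\lambda p)=\theta\sigma/\sigma. \tag{4.4}$$

The derivation $\theta$ acts on coefficients and does not lower the order. Hence $\operatorname{ord}\partial_\lambda p\ge0$. Since $A(q,0)$ is nilpotent, we also have $\operatorname{ord}p>0$. An order strictly between $0$ and $1$ would give $\operatorname{ord}\partial_\lambda p<0$. Therefore $\operatorname{ord}p\ge1$ for every eigenvalue $p$.

The $j$-th elementary symmetric function of the eigenvalues is thus divisible by $\lambda^j$. It is also a homogeneous polynomial of degree $j$ in $q$ and $\lambda$. So it is a constant multiple of $\lambda^j$. ∎

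**Lemma 4.5.** *If the characteristic polynomial of $A(q,\lambda)$ does not depend on $q$, then $L$ decays rapidly.*

*Proof.* Set $z=1$, fix $\Theta$ and $\eta$, and let $\lambda$ be $\eta$-regular with $|\lambda|\ge1$. Put $v=q/\lambda$ and $G=\operatorname{diag}(g_a)$. By homogeneity,
$$A(q,\lambda)=\lambda\cdot\lambda^{-G}A(v,1)\,\lambda^{G}.$$
By assumption, the eigenvalues of $A(v,1)$ are the constants $m_i$. Intersect a complete invariant flag over $\mathbb C(v)$ with $\mathbb C[v]^r$. Since $\mathbb C[v]$ is a principal ideal domain, we obtain $P(v)\in GL_r(\mathbb C[v])$ with
$$P^{-1}A(v,1)P=\mathbf m'+U(v).$$
Here $\mathbf m'$ is diagonal with entries among the $m_i$, and $U$ is strictly upper triangular.

Let $\Lambda=\operatorname{diag}(|\lambda|^{-1/r},|\lambda|^{-2/r},\dots,|\lambda|^{-1})$, and put
$$J(v)=L(\lambda v,\lambda)\,\lambda^{-G}P(v)\Lambda=\sum_dv^dJ_d.$$
With $\delta=\bigoplus_i\delta_i$, equation (2.1) becomes
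$$\theta J=J(\lambda\mathbf m'+E)-(\lambda\mathbf m+\delta)J,\qquad
E=\Lambda^{-1}(\lambda U+P^{-1}\theta P)\Lambda=\sum_jv^jE_j. \tag{4.6}$$

Conjugation by $\Lambda$ multiplies the $(a,b)$ entry by $|\lambda|^{(a-b)/r}$. Hence $E$ is a polynomial in $v$ of bounded degree, with coefficients of size $O(|\lambda|^{1-1/r})$. Also $E_0$ is strictly upper triangular, because $\theta P$ vanishes at $v=0$. For $d\geq1$, the coefficient of $v^d$ in (4.6) is
$$(\mathcal D_d+\mathcal N)J_d=\sum_{j\ge1}J_{d-j}E_j, \tag{4.7}$$
where
$$\mathcal D_dQ=dQ+\lambda(\mathbf mQ-Q\mathbf m'),\qquad \mathcal NQ=\delta Q-QE_0.$$

The operator $\mathcal D_d$ multiplies each entry by a number $d+(m_i-m_{i'})\lambda$. Let $\eta_d\ge\eta$ be the least absolute value of these numbers. Both $\delta$ and $E_0$ are strictly triangular, so $(\mathcal D_d^{-1}\mathcal N)^{2r}=0$.

Choose $\Xi=C(\Theta)\,|\lambda|^{1-1/r}\geq 2$ which bounds both the operator norm of $\mathcal N$ and $r\sum_j\Theta^j\|E_j\|$. Put $y_d=\max_{j\le d}\Theta^j\|J_j\|$. Inverting (4.7) by a finite geometric series gives
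$$y_d\le y_{d-1}\cdot\max\Big(1,\ \sum_{j=1}^{2r}(\Xi/\eta_d)^j\Big).$$
The last factor equals $1$ when $\eta_d\ge2\Xi$. There are at most $r^2(4\Xi+1)$ other values of $d$, and for each of them the factor is at most $2r(\Xi/\eta)^{2r}$. Also $y_0$ grows at most polynomially in $|\lambda|$. Since $\Xi\log\Xi=o(|\lambda|)$, we conclude that
$$\|J_d\|\le\Theta^{-d}e^{o(|\lambda|)},$$
uniformly in $d$.

Finally, $L(\lambda v,\lambda)=J\Lambda^{-1}P^{-1}\lambda^G$, and $P^{-1}$ is a fixed polynomial matrix. The same bound therefore holds for $\lambda^dL_d(\lambda)$. This is (3.2). ∎

## 5. Extremal rays of projective manifolds

We return to the notation of the introduction. Thus $\varphi:X\to Y$ contracts $R$, and $(X',F)$ is a transversal germ over $y$.

For $d\ge1$, let $\overline M(X,d)$ be the space of two-pointed genus zero stable maps of anticanonical degree $d$ which are contracted by $\varphi$. These are exactly the maps of that degree whose classes lie in $R$. Define operators on $H^*(X)$ by
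$$\Gamma_d^X(\alpha)=\mathrm{ev}_{2*}\big(\mathrm{ev}_1^*\alpha\cap[\overline M(X,d)]^{\mathrm{vir}}\big),\qquad
A_R=c_1(X)\cup{}+\sum_{d\ge1}d\,q^d\,\Gamma^X_d. \tag{5.1}$$
The sum is finite, since $\Gamma_d^X$ lowers degree by $d-1$. For a conical contraction $W$, the same formula gives $A(q,0)$, by the divisor equation.

**Theorem 5.2.** *Under any of the conditions of Theorem A, the operator $A_R$ is not nilpotent.*

*Proof.* First we choose a conical contraction $W$ whose reduced central fiber is $F$. In case (i), it is given.

In case (ii), $Y'$ is normal by Bertini's theorem, and $X'\to Y'$ is small near $y$ with $-K_{X'}$ relatively ample. So near $y$,
$$X'=\operatorname{Proj}\bigoplus_{m\ge0}\mathcal O_{Y'}(-mK_{Y'}).$$
By assumption, $(Y',y)$ is analytically isomorphic to $(Y_0,o)$, where $Y_0$ is affine and has a $\mathbb C^*$-action contracting it to $o$. The anticanonical algebra of $Y_0$ is finitely generated, as this can be checked after completion at $o$ and $Y_0$ is smooth elsewhere. Its $\operatorname{Proj}$ inherits the action, and is a conical contraction with germ $(X',F)$. Thus (ii) is a special case of (i).

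In case (iii), let $W$ be the total space of $N=N_{F/X'}$, with the scaling action. Since $N^*$ is ample, $W$ is projective over its affinization, and only the zero section is contracted. The class $-K_W$ is the pullback of the ample class $-K_X|_F$. So $W$ is a conical contraction.

In every case $H^*(W)\cong H^*(F)$, and all compact curves of $W$ lie in $F$. To see the latter in case (i), note that any other compact curve could be moved by $T$ into a small neighborhood of $F$. This would contradict the fact that $y$ is isolated in $\Sigma\cap Y'$.

Next we show that restriction $H^*(X)\to H^*(F)\cong H^*(W)$ intertwines $\Gamma_d^X$ and $\Gamma_d^W$.

The submanifold $X'$ is cut out by sections of a line bundle pulled back from $Y$, and this bundle is trivial on the curves in question. Hence $\overline M(X',d)=\mathrm{ev}_2^{-1}(X')$, and its virtual class is the Gysin pullback of $[\overline M(X,d)]^{\mathrm{vir}}$ by [5]. Therefore
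$$\Gamma^X_d(\alpha)|_{X'}=\Gamma_d^{X'}(\alpha|_{X'}).$$
The maps lying over $y$ form an open and closed substack $\mathfrak M\subset\overline M(X',d)$. The other maps contribute classes supported away from $F$. Thus $\Gamma^X_d(\alpha)|_F$ is the image of $\alpha|_F$ under a composition
$$H^*(F)\longrightarrow H_*(F)\longrightarrow H^*(F). \tag{5.3}$$
The first arrow is the correspondence $[\mathfrak M]^{\mathrm{vir}}$. The second is Poincaré duality in $X'$ followed by restriction to $F$. The operator $\Gamma_d^W$ has the same description.

In case (i), the second arrow of (5.3) depends only on a neighborhood of $F$. The stack $\mathfrak M$ and its obstruction theory depend only on the formal neighborhood. The formal neighborhoods of $F$ in $X'$ and in $W$ are isomorphic by GAGA. So the two compositions agree.

In case (iii), the second arrow is multiplication by the Euler class $e(N)$, for both $X'$ and $W$. Since $N^*$ is ample, $H^0(C,f^*N)=0$ for every nonconstant genus zero stable map $f:C\to F$. Hence all infinitesimal deformations of $f$ remain in $F$, and both moduli spaces coincide with the space $\overline M(F,d)$ of maps to $F$ of $-K_X$-degree $d$. By the excess formula [1], both virtual classes equal
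$$e(R^1\pi_*f^*N)\cap[\overline M(F,d)]^{\mathrm{vir}}$$
(compare the obstruction bundle formula in [12, §3]). Again the two compositions agree.

Finally, $c_1(X)|_F=c_1(W)|_F$. Therefore $A_R^j(1)$ restricts to $A(q,0)^j(1)$, the $j$-th quantum power of $c_1(W)$. By Theorem B, this is nonzero for every $j$. ∎

*Proof of Theorem A.* Cup product with $c_1(X)$ is nilpotent. By Theorem 5.2 and (5.1), some $\Gamma^X_d$ is nonzero. By Poincaré duality, $\langle\alpha,\gamma\rangle^X_{0,2,\beta}\ne0$ for some $\alpha$, $\gamma$ and some nonzero $\beta\in R$. ∎

*Proof of Corollary C.* The algebraic invariant just found equals the symplectic one [8, 16], which is constant under symplectic deformation. So for every symplectic form $\omega$ in the deformation class, and every $\omega$-compatible almost complex structure, the class $\beta$ is represented by a pseudoholomorphic stable map of genus zero. In particular $\omega(\beta)>0$. Taking the complex structure of the given Kähler manifold proves the second assertion. ∎

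## 6. Examples

Let $F$ be a Fano manifold, and let $\mathcal E$ be any ample vector bundle such that $-K_F-\det\mathcal E$ is ample. The total space of $\mathcal E^*$ is a conical contraction, which is small when $\mathcal E$ has rank at least two. No splitting or global generation of $\mathcal E$ is needed. For instance, let $F$ be the Grassmannian of $k$-planes in $\mathbb C^n$, with $2\le k\le n-2$. Let $\mathcal E=Q(1)$, where $Q$ is the universal quotient bundle. On a line, $\mathcal E^*$ restricts to $\mathcal O(-2)\oplus\mathcal O(-1)^{\oplus(n-k-1)}$, so the lines move in excess dimension.

The central fiber can also be singular. Let $x_0,\dots,x_n$ be coordinates on $\mathbb P^n$, and let $y_1,\dots,y_b$ be the fiber coordinates on the total space of $\mathcal O(-1)^{\oplus b}$. Let $g(x_1,\dots,x_n)$ be a nonsingular cubic form, and put
$$W=\{g(x_1,\dots,x_n)+x_0^4\,y_1=0\}.$$
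This variety is smooth, and $-K_W=\mathcal O(n-b-2)$. Give $x_0$ weight $0$, the other $x_i$ weight $1$, and the $y_j$ weight $3$. For $b\ge2$ and $n\ge b+3$, we obtain a small conical contraction whose central fiber is the projective cone over the cubic $g=0$.

Lastly, the ampleness of $-K_W$ cannot be weakened to nefness. The variety $T^*\mathbb P^n$ satisfies all the other conditions, and its non-equivariant quantum product is the cup product [2]. There the Novikov variable has degree zero, so the last step of Lemma 4.2 fails.
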